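\documentclass{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algorithmic}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\load}{\operatorname{load}}
\newcommand{\dist}{\operatorname{dist}}

\title{Approximate Schur Complements\\ for Nonlinear Graph Laplacians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The interior of a linear resistor network can be eliminated exactly: its Schur complement is again a resistor network. For cut capacities, vertex sparsifiers achieve the same up to a factor logarithmic in the number $k$ of terminals. We show that approximate elimination is possible for {\it every} undirected network with convex edge potentials. There is always a network on the terminals alone whose potential matches the effective potential of the original, up to a rescaling of the voltages by $O(\log^3 k)$. The bound does not depend on the size of the network, and the edge potentials need no smoothness, growth or aspect-ratio condition.

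In dual form, this is a {\it vertex sparsifier for minimum-cost flow}, which we compute in deterministic polynomial time. The proof builds one routing network for each scale of demand. These networks cannot always be embedded together in the original one with low congestion, but a level-set argument shows that their potentials may still be added. We also prove that a rescaling by $\Omega(\log k/\log\log k)$ can be necessary.
\end{abstract}

\section{Introduction}\label{sec:intro}

Eliminating vertices is a basic operation on electrical networks. Under the names of Kron reduction and Schur complement, it is used in circuit theory and power systems~\cite{Kron,DB}, in Laplacian solvers~\cite{KS}, and in dynamic graph algorithms~\cite{DGGP}. These applications rest on a closure property. Fix voltages $y$ on a set $K$ of terminals and minimize the potential $\sum_{uv\in E}c_{uv}(x_u-x_v)^2$ over the voltages of the other vertices. The result is $\sum_{s,t\in K}c'_{st}(y_s-y_t)^2$ for some $c'\ge 0$. A network of any size can thus be replaced by a network on its $k=|K|$ terminals.

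For the cut potential $\sum_{uv}c_{uv}|x_u-x_v|$ this property fails, but Moitra~\cite{Moitra} showed that it holds approximately, with a loss that depends only on $k$. Such vertex sparsifiers can be computed with loss $O(\log k/\log\log k)$~\cite{CLLM,EGKRTT,MM}, and a loss of $(\log k)^{1/2-o(1)}$ can be necessary~\cite{MM}.

\paragraph{From linear to nonlinear networks}
Both examples belong to the theory of monotone networks~\cite{Minty,RockNF}, where every edge carries its own convex potential. This theory covers nonlinear resistors, $p$-Laplacians, minimum-cost flows and congestion models; see~\cite{Livne} for a recent algorithmic treatment. Much less is known about elimination at this level of generality. Van der Schaft, Besselink and Huijzer~\cite{SBH} obtain an exact Kron reduction under additional assumptions on the network. Some assumption is needed, as Kalman and Krauthgamer~\cite{KK} show that exact star--mesh transformations fail already for power-law potentials.

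This leaves the question of whether Moitra's approximate elimination extends to all convex potentials. Joining each pair of terminals by its two-terminal effective potential loses a factor polynomial in $k$. We know of no better bound in terms of $k$ alone, even for networks with capacities and linear costs. The difficulty is that the geometry of a nonlinear network changes with the operating point. Small flows take short, thin paths and large flows take long, wide ones, and there is no bound on the number of such regimes.

\paragraph{This paper}
We answer the question positively. Every network with even convex edge potentials has an approximate Schur complement with polylogarithmic loss in $k$, and a nearly logarithmic loss is unavoidable. Section~\ref{sec:contributions} gives the precise statements.

\paragraph{Other related work on flows with lengths}
Ghaffari, Haeupler and Zuzic~\cite{GHZ} construct oblivious routings that control congestion and path length together, and Haeupler et al.~\cite{HHLRS} construct flow emulators with few steps. Their guarantees depend on the total number of vertices. They also treat one length bound at a time, or assume polynomially bounded data.

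Our routing step borrows several known ideas. Combining edge prices and lengths into one metric is the approach of~\cite{GHZ}. Passing from prices to congestion follows R\"acke~\cite{Racke} and, for terminals, Englert et al.~\cite{EGKRTT}. Routing through random hubs at geometrically growing distances is modeled on oblivious routings for transshipment~\cite{Li,RGHZL}. The new steps are those that remove all dependence on the range of the lengths (Lemma~\ref{lem:overlap}) and of the capacities (Section~\ref{sec:combine}).

\section{Background: nonlinear networks}\label{sec:background}

A {\it network} $G=(V,E,\varphi)$ is a finite undirected multigraph without loops, together with an even convex function $\varphi_e:\R\to[0,\infty)$ with $\varphi_e(0)=0$ for each edge $e$. Its {\it potential} is
\[
\cU_G(x)=\sum_{e=uv\in E}\varphi_e(x_u-x_v),\qquad x\in\R^V .
\]
The subdifferential $\partial\,\cU_G$ is the nonlinear Laplacian of $G$. It maps voltages to the external currents that sustain them.

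\paragraph{Effective potentials}
Given terminals $K\subseteq V$ with $|K|=k\ge2$, the {\it effective potential} is
\[
\cU_{G/K}(y)=\min\{\cU_G(x): x\in\R^V,\ x|_K=y\},\qquad y\in\R^K .
\]
It is convex and vanishes at $0$. As the $\varphi_e$ need not be homogeneous, we measure approximation by a rescaling of the voltages.

\begin{definition}
For $\alpha\ge1$, a network $H$ with vertex set $K$ is an {\it $\alpha$-Schur complement} of $G$ if
\[
\cU_{G/K}(y)\ \le\ \cU_H(y)\ \le\ \cU_{G/K}(\alpha y)\qquad\text{for all }y\in\R^K .
\]
\end{definition}

For quadratic potentials the usual Schur complement has $\alpha=1$. For cut potentials the inequalities are those of a cut sparsifier of quality $\alpha$.

\paragraph{Flows with convex costs}
Charge $\varphi_e^*(g)$ for sending $g$ units of flow along $e$, where $\varphi_e^*$ is the convex conjugate. Let $\cost_G(b)\in[0,\infty]$ be the least cost of a flow with net outflows $b\in\R^K$ at the terminals and $0$ elsewhere. By Fenchel duality~\cite{RockNF}, $\cost_G$ is the conjugate of $\cU_{G/K}$.

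\paragraph{Example: hinge networks}
An edge of capacity $c_e>0$ and length $\ell_e\ge0$ costs $\ell_e|g|$ for $|g|\le c_e$, and carries no larger flow. Its potential is
\[
\varphi_e(z)=c_e\,(|z|-\ell_e)_+ .
\]
We call $G$ a {\it hinge network} if all its edges have this form. Hinge networks are exactly the undirected minimum-cost flow networks.

\section{Our contributions}\label{sec:contributions}

Our main result bounds the loss by a function of the number of terminals only.

\begin{theorem}\label{thm:main}
For every $k\ge2$ there are $\gamma=O(\log k)$ and $\lambda=O(\log^2k)$, both at least $1$, with the following property. For every network $G$ with a set $K$ of $k$ terminals, there is a network $H$ with vertex set $K$ such that
\begin{equation}\label{eq:main}
\cU_{G/K}(y)\ \le\ \cU_H(y)\ \le\ \gamma\cdot\cU_{G/K}(\lambda y)\qquad\text{for all }y\in\R^K .
\end{equation}
In particular, $H$ is an $\alpha$-Schur complement with $\alpha=\gamma\lambda=O(\log^3k)$. If $G$ is a hinge network with rational data, then $H$ can be taken to be a hinge network and computed in deterministic polynomial time.
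\end{theorem}

Taking conjugates gives the statement for flows.

\begin{corollary}\label{cor:flow}
The network $H$ satisfies $\cost_G(b/\alpha)\le\cost_H(b)\le\cost_G(b)$ for all $b\in\R^K$. For hinge networks, every demand routable in $G$ is routable in $H$ at no greater cost. Conversely, every demand routable in $H$ at cost $C$ is routable in $G$ with congestion $O(\log^3k)$ at cost $O(\log^2k)\cdot C$.
\end{corollary}

The technical contributions are as follows.
\begin{itemize}
\item In Section~\ref{sec:single}, we construct a network on the terminals that routes all multicommodity flows at {\it one scale of demand}. It does so for all path lengths at once, with no dependence on their range.
\item In Section~\ref{sec:combine}, we show that no such network exists for all scales of demand together, if it must embed in $G$ with congestion $o(k)$. We then {\it add up the scales} by a different argument, based on the level sets of the voltages.
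\item In Section~\ref{sec:lower}, we prove a {\it lower bound} of $\alpha=\Omega(\log k/\log\log k)$. The optimal loss is therefore polylogarithmic. We do not determine its exponent, which lies between $1$ and $3$.
\end{itemize}

\paragraph{Paper organization}
Section~\ref{sec:hinge} reduces the problem to one about paths. Notation is collected in Section~\ref{sec:notation} of the Supplementary Material, and all proofs are in Section~\ref{sec:proofs}.

\section{Hinge networks and path flows}\label{sec:hinge}

Every edge potential is a limit of sums of hinges. Since our bounds do not depend on the number of edges, they pass to the limit.

\begin{lemma}\label{lem:limit}
Fix $k,\gamma,\lambda$. If every hinge network with $k$ terminals admits an $H$ satisfying~\eqref{eq:main}, then so does every network with $k$ terminals.
\end{lemma}

From now on $G$ is a hinge network with at least one edge. For a pair $p=\{s,t\}$ of distinct terminals, let $\cP_p$ be the set of simple $s$--$t$ paths in $G$, and let $\cP=\bigcup_p\cP_p$. Write $\Delta_p=\Delta_p(y)=|y_s-y_t|$.

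A {\it path flow} is a function $f:\cP\to\R_{\ge0}$. Its {\it demands} are $d_p=\sum_{P\in\cP_p}f_P$. Its {\it congestion} is $\max_e\load_e(f)/c_e$, where $\load_e(f)=\sum_{P\ni e}f_P$. The next lemma is a consequence of linear programming duality.

\begin{lemma}\label{lem:duality}
For every $y\in\R^K$ there is a path flow $f$ of congestion at most $1$ such that $\cU_{G/K}(y)\le\sum_pd_p\Delta_p$, and every path $P\in\cP_p$ used by $f$ has length $\ell(P)\le\Delta_p$.
\end{lemma}

\paragraph{Designs}
A path flow $h$ can also be viewed as a multigraph on $K$. Each path $Q$ becomes an edge between its endpoints, with capacity $h_Q$ and length $\ell(Q)$. We call $h$ a {\it design} when we view it in this way.

\begin{definition}
A design $h$ {\it serves} a path flow $f$ with {\it stretch} $\sigma$ if one can send $d_p$ units between the terminals of every pair $p$ simultaneously in the multigraph $h$, within its capacities, along walks of length at most $\sigma L_p$. Here $L_p$ is the greatest length of a path of $\cP_p$ used by $f$.
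\end{definition}

If several designs serve $f$ with stretch $\sigma$, then so does any convex combination of them, by combining the routings.

\section{Routing at one scale of demand}\label{sec:single}

For $\kappa>0$, a {\it $\kappa$-request} is a path flow of congestion at most $1$ whose nonzero demands all lie in $[\kappa,k\kappa]$. The lengths of its paths are unrestricted.

\begin{theorem}\label{thm:single}
There are $\sigma=O(\log^2k)$ and $\beta=O(\log^3k)$, depending only on $k$, such that for every $\kappa>0$ some design of congestion at most $\beta$ serves every $\kappa$-request with stretch $\sigma$. For rational data it can be computed in deterministic polynomial time.
\end{theorem}

By scaling the capacities we may take $\kappa=1$. We first solve an averaged problem. Let $w\in\R^E_{\ge0}$ be {\it prices} with $\sum_ec_ew_e=1$, and let $w(Q)=\sum_{e\in Q}w_e$. We look for a design of small total price $\sum_Qh_Qw(Q)$. Set
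\[
R=\lceil\log_2k\rceil,\qquad A=2R+2,\qquad J=5R+1,\qquad \tau_j=2^jk^{-5}\quad(0\le j\le J),
\]
so that $\tau_J\ge2$. Let $\cL$ consist of $0$ and the numbers $\ell_{\min}2^b$, $b=0,1,\dots$, up to the first that is at least $\sum_e\ell_e$. Here $\ell_{\min}$ is the least positive edge length; if there is none, $\cL=\{0\}$.

\paragraph{Hub distributions}
For a level $j$ and $L\in\cL$, let $\delta_{j,L}$ be the shortest-path distance in $G$ when edge $e$ has weight $w_e/\tau_j+\ell_e/L$. We read $0/0$ as $0$ and $\ell/0$ as $\infty$ for $\ell>0$. This distance is non-increasing in both $j$ and $L$. For $v\in V$ and $z\in K$, define
\[
W_{j,L}(v,z)=2^{-\min\{\lceil\delta_{j,L}(v,z)\rceil,\,R+1\}},\qquad
Z_{j,L}(v)=\sum_{z\in K}W_{j,L}(v,z),\qquad
\pi_{j,L}(v,z)=\frac{W_{j,L}(v,z)}{Z_{j,L}(v)} .
\]
A unit of flow on a path of length about $L$ from $s$ will visit a sequence of hubs, the $j$-th drawn roughly from $\pi_{j,L}(s,\cdot)$. One design must accommodate every $L$, so we provide for the worst case:
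\[
\omega_j(v;z,z')=\max_{L\in\cL}\ \pi_{j-1,L}(v,z)\,\pi_{j,L}(v,z'),\qquad 1\le j\le J .
\]
The weights $W_{j,L}$ only grow with $L$, and they stay in a bounded range. As a result, the maximum costs a logarithm of $k$, however large $\cL$ is.

\begin{lemma}\label{lem:overlap}
For all $v\in V$ and $1\le j\le J$, we have $\sum_{z,z'\in K}\omega_j(v;z,z')\le4R+10$.
\end{lemma}

\paragraph{Paths between hubs}
Let $z\ne z'$ be terminals and suppose $\delta_{j,L}(z,z')\le A$ for some $L\in\cL$. Take the least such $L$, and let $Q_j(z,z')=Q_j(z',z)$ be a shortest path for $\delta_{j,L}$. Otherwise $Q_j(z,z')$ is undefined. By construction,
\begin{equation}\label{eq:Q}
w(Q_j(z,z'))\le A\tau_j,\qquad\text{and}\qquad \ell(Q_j(z,z'))\le AL\ \text{ for every $L\in\cL$ with }\delta_{j,L}(z,z')\le A .
\end{equation}

\begin{algorithm}[h]
\caption{A design of small price for $1$-requests}\label{alg:design}
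\begin{algorithmic}[1]
\STATE {\bfseries Input:} hinge network $G$, terminals $K$, prices $w\ge0$ with $\sum_ec_ew_e=1$.
\STATE $h\gets0$
\FOR{each unordered pair $\{z,z'\}$ for which $Q_0(z,z')$ is defined}
\STATE add capacity $k^3$ to $Q_0(z,z')$ \hfill $\triangleright$ Cheapest level
\ENDFOR
\FOR{$j=1,\dots,J$ and each ordered pair $(z,z')$ for which $Q_j(z,z')$ is defined}
\STATE add capacity $2^{12}\sum_{e\in E}\frac{c_ew_e}{\tau_{j-1}}\sum_{v\in e}\omega_j(v;z,z')$ to $Q_j(z,z')$ \hfill $\triangleright$ Hops between levels
\ENDFOR
\RETURN $h$
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:price}
The output $h$ of Algorithm~\ref{alg:design} serves every $1$-request with stretch $\sigma=4A(J+1)$, and
\[
\sum_{e}w_e\load_e(h)\ \le\ \beta_0:=A+2^{14}JA(4R+10).
\]
\end{lemma}

Theorem~\ref{thm:single} follows with $\beta=4\beta_0$ by running Algorithm~\ref{alg:design} inside a multiplicative weights loop.

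\section{Adding up the scales}\label{sec:combine}

Theorem~\ref{thm:main} would follow at once from a single design of polylogarithmic congestion that serves flows of all sizes. Such a design need not exist.

\begin{proposition}\label{prop:nodesign}
For all $k\ge2$ and $\sigma\ge1$ there is a hinge network with $k$ terminals in which any design that serves all path flows of congestion at most $1$ with stretch $\sigma$ has congestion at least $(k-1)/2$.
\end{proposition}

We therefore do not try to embed $H$ in $G$. Multiplying all capacities by a constant multiplies the potentials by the same constant, so we may assume $c_e\ge k^2$ for all $e$. For each integer $0\le i\le\log_k\sum_ec_e$, let $h^{(i)}$ be the design of Theorem~\ref{thm:single} for $\kappa=k^i$. Its capacity between the terminals of a pair $p$, at length at most $L$, is
\[
C_{i,p}(L)=\sum_{Q\in\cP_p:\ \ell(Q)\le L}h^{(i)}_Q .
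\]
We discard capacity that is far too small or far too large for scale $i$:
\begin{equation}\label{eq:trunc}
\widehat C_{i,p}(L)=
\begin{cases}
\min\{C_{i,p}(L),\,k^{i+3}\}&\text{if }C_{i,p}(L)\ge k^{i-2},\\
0&\text{otherwise,}
\end{cases}
\qquad\quad
\widehat C_p=\sum_i\widehat C_{i,p}.
\end{equation}
The network $H$ joins the terminals of each pair $p$ by an edge with potential
\begin{equation}\label{eq:psi}
\psi_p(z)=16\int_0^{|z|}\widehat C_p(4\sigma r)\,dr .
\end{equation}
Since $\widehat C_p$ is a non-decreasing step function, $\psi_p$ is a finite sum of hinges. The two inequalities in~\eqref{eq:main} come from the two lemmas below. The first says that the truncation leaves enough capacity.

\begin{lemma}\label{lem:enough}
For all $y\in\R^K$, we have $\cU_{G/K}(y)\le8\sum_p\Delta_p\,\widehat C_p(2\sigma\Delta_p)$.
\end{lemma}

The second says that the sum over scales costs only a constant factor more than one scale.

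\begin{lemma}\label{lem:levels}
For all $y\in\R^K$, we have $\sum_p\Delta_p\,\widehat C_p(\Delta_p/4)\le96\,\beta\cdot\cU_{G/K}(y)$.
\end{lemma}

To prove it, we extend $y$ to $G$ and write the potential as an integral over voltage levels. Each level is crossed by some total capacity of steep edges. A scale far below this capacity contributes a term of a geometric series. A scale far above it can pass only a small part of its flow through those edges, so it can be charged to other levels. Each level is then responsible for a bounded number of scales.

\section{A lower bound}\label{sec:lower}

A single network on the terminals has to respect the capacities and the distances of $G$ together. On graphs of large girth these two requirements conflict.

\begin{theorem}\label{thm:lower}
For every sufficiently large $k$ there is a hinge network with $k$ terminals, unit capacities and lengths in $\{0,1\}$, every $\alpha$-Schur complement of which has $\alpha=\Omega(\log k/\log\log k)$.
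\end{theorem}

The bound allows $H$ to use arbitrary even convex potentials. It would be interesting to close the gap with Theorem~\ref{thm:main}. Our three logarithms come from the number $J$ of price levels, the hub radius $A$, and Lemma~\ref{lem:overlap}.

\newpage
\appendix
\section*{Supplementary Material}

\section{Notation and mathematical preliminaries}\label{sec:notation}

We write $a_+=\max\{a,0\}$, and $\one_s$ for the indicator vector of $s$. The letters $p$ and $q$ denote unordered pairs of distinct terminals. There are fewer than $k^2/2$ such pairs.

\paragraph{Convex functions}
If $F$ is convex and $F(0)=0$, then $\gamma F(y)\le F(\gamma y)$ for $\gamma\ge1$. An even convex function on $\R$ is non-decreasing in $|z|$. Hence clipping the entries of $x$ to $[\min y,\max y]$ does not increase $\cU_G(x)$, and the minimum defining $\cU_{G/K}(y)$ is attained in $[\min y,\max y]^V$.

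We use one compactness result~\cite[Theorem~10.9]{RockCA}. A pointwise bounded sequence of finite convex functions on $\R$ has a subsequence that converges, uniformly on compact sets, to a finite convex function.

\paragraph{Graphs of large girth}
For all integers $d,g\ge3$ there is a connected $d$-regular graph of girth at least $g$ with at most $d^g$ vertices. This is a weak form of the bound of Erd\H{o}s and Sachs~\cite{ES}.

\section{Deferred proofs}\label{sec:proofs}

\subsection{Deferred proofs from Section~\ref{sec:hinge}}

\begin{proof}[{\bf Proof of Lemma~\ref{lem:limit}}]
Let $\varphi_e^{(n)}$ interpolate $\varphi_e$ linearly between the multiples of $1/n$ in $[-n,n]$, and extend it linearly outside this interval. It is even, convex, piecewise linear and zero at $0$, so it is a finite sum of hinges. Replacing each edge by the corresponding parallel edges gives a hinge network $G_n$. We have $\varphi_e^{(n)}\to\varphi_e$ uniformly on compact sets. The minima defining $\cU_{G_n/K}(y)$ are attained in one compact set, so $\cU_{G_n/K}\to\cU_{G/K}$ pointwise.

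Let $H_n$ satisfy~\eqref{eq:main} for $G_n$, and let $\psi^{(n)}_p$ be the sum of its edge potentials between the terminals of $p=\{s,t\}$. Then
\[
0\le\psi_p^{(n)}(z)\le\cU_{H_n}(z\one_s)\le\gamma\,\cU_{G_n/K}(\lambda z\one_s),
\]
which is bounded in $n$ for each $z$. Along a subsequence, every $\psi_p^{(n)}$ converges to a finite convex function $\psi_p$, which is even and zero at $0$. The network with potentials $\psi_p$ satisfies~\eqref{eq:main} for $G$.
\end{proof}

\begin{proof}[{\bf Proof of Lemma~\ref{lem:duality}}]
Orient the edges arbitrarily. We have $c(|z|-\ell)_+=\max_{|g|\le c}(gz-\ell|g|)$. Linear programming duality then gives
\[
\cU_{G/K}(y)=\max_g\ \sum_{s\in K}y_s\,b_s(g)-\sum_e\ell_e|g_e| .
\]
The maximum is over flows $g\in\R^E$ with $|g_e|\le c_e$ that are conserved outside $K$, and $b_s(g)$ is the net outflow at $s$.

Decompose an optimal $g$ into cycles and simple paths between distinct terminals, all following the direction of $g$ on each edge. A cycle contributes a non-positive amount to the objective. A path $P$ from $s$ to $t$ of weight $f_P$ contributes $f_P(y_s-y_t-\ell(P))$. Discard the cycles and the paths with negative contribution. Each remaining $P\in\cP_p$ has $\ell(P)\le\Delta_p$ and contributes at most $f_P\Delta_p$.
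\end{proof}

\subsection{Deferred proofs from Section~\ref{sec:single}}

\begin{proof}[{\bf Proof of Lemma~\ref{lem:overlap}}]
Every weight $W_{j,L}(v,z)$ lies between $2^{-R-1}>1/(4k)$ and $1$. Therefore the product $N(L)=Z_{j-1,L}(v)\,Z_{j,L}(v)$ lies in $(2^{-4},2^{2R}]$. For each of the $2R+5$ integers $b\in[-4,2R]$, let
\[
\cL_b=\{L\in\cL:\ 2^b\le N(L)<2^{b+1}\}.
\]
If $\cL_b$ is nonempty, let $L_b$ be its largest element. The weights are non-decreasing in $L$, so for $L\in\cL_b$,
\[
\pi_{j-1,L}(v,z)\,\pi_{j,L}(v,z')\le2^{-b}\,W_{j-1,L_b}(v,z)\,W_{j,L_b}(v,z').
\]
The right-hand side does not depend on $L$, and its sum over $z,z'$ is $2^{-b}N(L_b)<2$. Summing over $b$ proves the lemma.
\end{proof}

\begin{proof}[{\bf Proof of Lemma~\ref{lem:price}}]
{\it The price.} We have $\sum_ew_e\load_e(h)=\sum_Qh_Qw(Q)$. By~\eqref{eq:Q}, level $0$ contributes at most $k^2\cdot k^3\cdot A\tau_0=A$. By~\eqref{eq:Q} and Lemma~\ref{lem:overlap}, each level $j\ge1$ contributes at most
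\[
A\tau_j\cdot2^{12}\sum_e\frac{c_ew_e}{\tau_{j-1}}\cdot2(4R+10)=2^{14}A(4R+10).
\]
The total is at most $\beta_0$.

{\it Hubs.} For a terminal $s$, let $\mu^s_{j,L}$ be the distribution $\pi_{j,L}(s,\cdot)$ conditioned on $\delta_{j,L}(s,z)\le R$. The excluded terminals have total weight at most $k2^{-R-1}\le1/2$, while $s$ itself has weight $1$. Hence $\mu^s_{j,L}(z)\le2\pi_{j,L}(s,z)$.

If $\delta_{j,L}(s,v)\le2$, the triangle inequality shows that $W_{j,L}(s,z)$ and $W_{j,L}(v,z)$ are within a factor of $4$ for every $z$. The same then holds for $Z_{j,L}(s)$ and $Z_{j,L}(v)$. We conclude that
\begin{equation}\label{eq:harnack}
\delta_{j,L}(s,v)\le2\quad\Longrightarrow\quad\mu^s_{j,L}(z)\le32\,\pi_{j,L}(v,z)\quad\text{for all }z\in K .
\end{equation}

{\it The routing.} Let $f$ be a $1$-request. Then $\sum_Pf_Pw(P)\le\sum_ec_ew_e=1$, so the paths of price greater than $2$ carry at most $1/2$ unit in total. Every nonzero demand is at least $1$. We can thus delete these paths and restore each demand by scaling up its remaining paths by a factor of at most $2$. Call the result $f'$. It has congestion at most $2$ and total demand at most $k^3/2$.

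Consider a path $P$ from $s$ to $t$ used by $f'$. Let $L$ be the least element of $\cL$ with $L\ge\ell(P)$, so that $L\le2\ell(P)$. Let $m$ be the least level with $\tau_m\ge w(P)$. It exists because $w(P)\le2\le\tau_J$. Then
\begin{equation}\label{eq:top}
\delta_{m,L}(s,v)\le2\qquad\text{for every vertex $v$ of $P$.}
\end{equation}
If $m=0$, we send the $f'_P$ units along the single edge $Q_0(s,t)$. Otherwise, draw independent hubs $z_j\sim\mu^s_{j,L}$ for $0\le j\le m$ and $z'_j\sim\mu^t_{j,L}$ for $0\le j<m$, and set $z'_m=z_m$. We split the $f'_P$ units according to the law of the walk
\[
s,\ z_0,\ z_1,\ \dots,\ z_m=z'_m,\ \dots,\ z'_1,\ z'_0,\ t .
\]
The hops $(s,z_0)$ and $(t,z'_0)$ use edges $Q_0$. For $1\le j\le m$, the hops $(z_{j-1},z_j)$ and $(z'_{j-1},z'_j)$ use edges $Q_j$. A hop between equal terminals is skipped.

The ends of a hop at level $j$ are at $\delta_{j,L}$-distance at most $2R+2=A$. This follows from the triangle inequality through $s$ or $t$, using $\delta_{j,L}\le\delta_{j-1,L}$ and, for the hop $(z'_{m-1},z'_m)$, using~\eqref{eq:top}. So the required edge is defined, and by~\eqref{eq:Q} it has length at most $AL$. There are at most $2(J+1)$ hops, so the walk has length at most $4A(J+1)\,\ell(P)$. This gives the stretch.

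{\it The capacities.} Each walk has at most two hops at level $0$, so these hops put at most $k^3$ units on any edge.

Now fix $1\le j\le m$ and an ordered pair $(z,z')$. Traverse $P$ from $s$, and let $P_j$ be the set of edges that we enter having paid a price less than $\tau_{j-1}$. Since $w(P)>\tau_{j-1}$, we have $\sum_{e\in P_j}w_e\ge\tau_{j-1}$. The vertex $v_e$ at which we enter $e\in P_j$ satisfies $\delta_{j,L}(s,v_e)\le\delta_{j-1,L}(s,v_e)\le2$. By independence and~\eqref{eq:harnack},
\[
\Pr[(z_{j-1},z_j)=(z,z')]\le2^{10}\,\omega_j(v_e;z,z')\qquad\text{for every }e\in P_j .
\]
Averaging over $P_j$ with weights $w_e$ gives
\begin{equation}\label{eq:hop}
\Pr[(z_{j-1},z_j)=(z,z')]\le2^{10}\sum_{e\in P}\frac{w_e}{\tau_{j-1}}\sum_{v\in e}\omega_j(v;z,z').
\end{equation}
The same bound holds for $(z'_{j-1},z'_j)$, by traversing $P$ from $t$. The only change occurs when $j=m$. Then $z'_m$ has law $\mu^s_{m,L}$, and~\eqref{eq:top} allows us to apply~\eqref{eq:harnack} to it at every vertex of $P$.

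Multiply~\eqref{eq:hop} by $f'_P$, sum over all $P$ and both halves of the walk, and use $\load_e(f')\le2c_e$. The total flow on hops $(z,z')$ of level $j$ is at most
\[
2^{12}\sum_e\frac{c_ew_e}{\tau_{j-1}}\sum_{v\in e}\omega_j(v;z,z'),
\]
which is the capacity that Algorithm~\ref{alg:design} reserves for them.
\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{thm:single}}]
Divide the capacities by $\kappa$, and multiply the final design by $\kappa$. This reduces to $\kappa=1$. Start with $T=0$ and $\Lambda_e=0$ for all $e$. While $T<1+\log_2|E|$, repeat the following step.

Run Algorithm~\ref{alg:design} with prices
\[
w_e=\frac{2^{\lfloor\Lambda_e\rfloor}}{c_e\sum_{e'}2^{\lfloor\Lambda_{e'}\rfloor}}
\]
to obtain a design $h$. Let $r_e=\load_e(h)/c_e$ and $\eta=1/\max\{1,\max_er_e\}$. Add $\eta$ to $T$, and add $\eta r_e$ to each $\Lambda_e$.

At the end, output the average of the designs with weights $\eta/T$. It serves every $1$-request with stretch $\sigma$, and its congestion is $\max_e\Lambda_e/T$.

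Let $\Phi=\sum_e2^{\Lambda_e}$. Since $2^u\le1+u$ for $u\in[0,1]$, Lemma~\ref{lem:price} shows that one step increases $\Phi$ by at most
\[
\eta\sum_e2^{\Lambda_e}r_e\ \le\ 2\eta\,\Phi\sum_ew_e\load_e(h)\ \le\ 2\eta\beta_0\,\Phi .
\]
Hence $\Lambda_e\le\log_2\Phi\le\log_2|E|+3\beta_0T$ at all times. At termination this is at most $4\beta_0T$, so the congestion is at most $\beta=4\beta_0$.

Each step increases $T$ or some $\Lambda_e$ by exactly $1$, and $T$ never exceeds $2+\log_2|E|$. There are therefore $O(\beta_0|E|\log(2|E|))$ steps. For rational data, $\cL$ has polynomial size and Algorithm~\ref{alg:design} consists of polynomially many shortest-path computations and rational operations. The prices depend on earlier steps only through the integers $\lfloor\Lambda_e\rfloor$, so all numbers have polynomial bit length.
\end{proof}

\subsection{Deferred proofs from Section~\ref{sec:combine}}

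\begin{proof}[{\bf Proof of Proposition~\ref{prop:nodesign}}]
We use a dyadic pattern familiar from lower bounds for online Steiner tree~\cite{IW}. Let $N=k-1$. Take a line with vertices $0,1,\dots,2^N$, whose edges have capacity $1$ and length $0$. Join a terminal $t_0$ to both ends of the line. For $1\le j\le N$, join a terminal $t_j$ to the odd multiples of $2^{N-j}$. The edges at $t_j$ have capacity $2$ and length $(4\sigma)^j$, for $0\le j\le N$.

Fix $j\ge1$. Each of the $2^{j-1}$ neighbors of $t_j$ is $2^{N-j}$ steps along the line from a neighbor of $t_{j-1}$, and these segments are edge-disjoint. So a path flow of congestion at most $1$ sends $2^{j-1}$ units from $t_j$ to $t_{j-1}$, on paths of length at most $2(4\sigma)^j$.

A design serving this flow has capacity at least $2^{j-1}$ on paths that start at $t_j$ and have length at most $2\sigma(4\sigma)^j<(4\sigma)^{j+1}$. Such a path avoids every $t_i$ with $i>j$. To reach another terminal, it must go along the line from an odd multiple of $2^{N-j}$ to an even one, which takes at least $2^{N-j}$ edges. These families of paths are disjoint for different $j$, since $j$ is the largest index of a terminal on the path. The total load on the $2^N$ edges of the line is thus at least $N2^{N-1}$.
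\end{proof}

\begin{proof}[{\bf Proof of Lemma~\ref{lem:enough}}]
Take the path flow of Lemma~\ref{lem:duality}. For each pair with positive demand, add $2$ units on one of the paths it already uses. This adds at most $k^2\le c_e$ to each load. Halve the result. We obtain a path flow $f$ of congestion at most $1$, whose nonzero demands lie in $[1,\sum_ec_e]$, such that
\begin{equation}\label{eq:padded}
\cU_{G/K}(y)\le2\sum_pd_p\Delta_p .
\end{equation}
Its paths for $p$ still have length at most $\Delta_p$.

Fix $i$, and let $D_i$ be the set of pairs with $k^i\le d_p<k^{i+1}$. The restriction of $f$ to $D_i$ is a $k^i$-request. So $h^{(i)}$ routes $d_p$ units for each $p\in D_i$ along walks of length at most $\sigma\Delta_p$. By removing loops, we may assume that no walk repeats a terminal.

Call an edge $Q\in\cP_q$ of the design {\it active} if $\ell(Q)\le2\sigma\Delta_q$. On a walk for $p$, the differences $\Delta_q$ of the edges sum to at least $\Delta_p$. Those of the inactive edges sum to at most $\sigma\Delta_p/(2\sigma)$. Hence those of the active edges sum to at least $\Delta_p/2$.

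Let $F_q$ be the total flow on the active edges of the pair $q$. Then $F_q\le C_{i,q}(2\sigma\Delta_q)$. Each walk uses the pair $q$ at most once, so also $F_q\le\sum_{p\in D_i}d_p\le k^{i+3}$. Call $q$ {\it light} if $F_q<k^{i-2}$. If $q$ is not light, then~\eqref{eq:trunc} gives $F_q\le\widehat C_{i,q}(2\sigma\Delta_q)$.

Discard all walks that use an active edge of a light pair. They carry at most $(k^2/2)\,k^{i-2}=k^i/2$ units in total, so each $p\in D_i$ keeps at least $d_p/2$ units. Summing the differences on active edges over the remaining walks,
\[
\sum_{p\in D_i}\frac{d_p}{2}\cdot\frac{\Delta_p}{2}\ \le\sum_{q\text{ not light}}F_q\Delta_q\ \le\ \sum_q\Delta_q\,\widehat C_{i,q}(2\sigma\Delta_q).
\]
Summing over $i$ and using~\eqref{eq:padded} completes the proof.
\end{proof}

\begin{proof}[{\bf Proof of Lemma~\ref{lem:levels}}]
Let $x\in\R^V$ be any extension of $y$. Call an edge $e=uv$ {\it steep} if $|x_u-x_v|\ge2\ell_e$. Say that it {\it crosses} a level $a\in\R$ if $a$ lies between $x_u$ and $x_v$. Let $S(a)$ be the total capacity of the steep edges that cross $a$. A steep edge satisfies $|x_u-x_v|\le2(|x_u-x_v|-\ell_e)_+$, so
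\begin{equation}\label{eq:coarea}
\int_\R S(a)\,da=\sum_{e=uv\text{ steep}}c_e|x_u-x_v|\ \le\ 2\,\cU_G(x).
\end{equation}

For each $i$ and $p=\{s,t\}$, let $m_{i,p}=\widehat C_{i,p}(\Delta_p/4)$. This is either $0$ or in $[k^{i-2},k^{i+3}]$. As $m_{i,p}\le C_{i,p}(\Delta_p/4)$, we can select a part of $h^{(i)}$ of total weight $m_{i,p}$, supported on paths in $\cP_p$ of length at most $\Delta_p/4$.

Let $I_p$ be the interval between $y_s$ and $y_t$. For $a\in I_p$, let $m_{i,p}(a)$ be the selected weight on paths that contain a steep edge crossing $a$. Set $m_{i,p}(a)=0$ for $a\notin I_p$.

Every level of $I_p$ is crossed by some edge of each selected path $Q$. The edges of $Q$ that are not steep cross a set of levels of measure at most $2\ell(Q)\le\Delta_p/2$. Therefore
\begin{equation}\label{eq:cross}
\int_{I_p}m_{i,p}(a)\,da\ \ge\ \frac{m_{i,p}\Delta_p}{2}.
\end{equation}
Put $B(a)=\beta S(a)$. The design $h^{(i)}$ has congestion at most $\beta$, and each $m_{i,p}(a)$ is at most $k^{i+3}$. So for each $i$ separately,
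\begin{equation}\label{eq:onescale}
\sum_pm_{i,p}(a)\ \le\ \min\{B(a),\,k^{i+5}\}.
\end{equation}

Let $X_i=\{a:\ 4B(a)\ge k^{i-2}\}$. If $m_{i,p}>0$ and $a\notin X_i$, then $m_{i,p}(a)\le B(a)\le m_{i,p}/4$. The levels outside $X_i$ thus contribute at most $m_{i,p}\Delta_p/4$ to the integral in~\eqref{eq:cross}. It follows that
\[
m_{i,p}\Delta_p\le4\int_{X_i}m_{i,p}(a)\,da ,
\]
which is also trivially true when $m_{i,p}=0$. Summing over $p$ and $i$ and using~\eqref{eq:onescale},
\[
\sum_p\Delta_p\,\widehat C_p(\Delta_p/4)\ \le\ 4\int_\R\ \sum_{i:\ a\in X_i}\min\{B(a),\,k^{i+5}\}\ da .
\]

Fix $a$ and write $B=B(a)$. The terms with $k^{i+5}<B$ form a geometric series with sum at most $2B$. Any other index with $a\in X_i$ satisfies $k^{i-4}\le B\le k^{i+5}$, because $k^2\ge4$. There are at most $10$ such indices. The integrand is therefore at most $12B(a)$, and by~\eqref{eq:coarea} the right-hand side is at most $96\beta\,\cU_G(x)$. Minimizing over $x$ proves the lemma.
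\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{thm:main}}]
By Lemma~\ref{lem:limit}, it suffices to treat hinge networks. If $G$ has no edges, take $H$ with no edges. Otherwise define $H$ by~\eqref{eq:psi}. Since $\widehat C_p$ is non-negative and non-decreasing,
\[
8\Delta\,\widehat C_p(2\sigma\Delta)\ \le\ \psi_p(\Delta)\ \le\ 16\Delta\,\widehat C_p(4\sigma\Delta)\qquad\text{for all }\Delta\ge0 .
\]
The left inequality and Lemma~\ref{lem:enough} give $\cU_{G/K}(y)\le\cU_H(y)$. The right inequality and Lemma~\ref{lem:levels}, applied to the vector $16\sigma y$, give
\[
\cU_H(y)\ \le\ \frac1\sigma\sum_p16\sigma\Delta_p\,\widehat C_p(4\sigma\Delta_p)\ \le\ \frac{96\beta}{\sigma}\ \cU_{G/K}(16\sigma y).
\]
This is~\eqref{eq:main} with $\lambda=16\sigma=O(\log^2k)$ and $\gamma=96\beta/\sigma=O(\log k)$. Both are at least $1$, since $\beta\ge\sigma\ge1$. By convexity, $\gamma\,\cU_{G/K}(\lambda y)\le\cU_{G/K}(\gamma\lambda y)$.

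For rational data there are polynomially many scales $i$, and each $h^{(i)}$ is computed by Theorem~\ref{thm:single}. A jump of height $c$ in $\widehat C_p$ at $L$ becomes an edge of $H$ with capacity $16c$ and length $L/(4\sigma)$.
\end{proof}

\begin{proof}[{\bf Proof of Corollary~\ref{cor:flow}}]
Conjugation reverses inequalities, and the conjugate of $y\mapsto\cU_{G/K}(\alpha y)$ is $b\mapsto\cost_G(b/\alpha)$. This gives the first claim. Conjugating~\eqref{eq:main} itself gives $\gamma\cost_G(b/(\gamma\lambda))\le\cost_H(b)$. In a hinge network, multiplying an optimal flow for $b/(\gamma\lambda)$ by $\gamma\lambda$ then routes $b$ with congestion at most $\gamma\lambda$ and cost at most $\lambda\cost_H(b)$.
\end{proof}

\subsection{Deferred proofs from Section~\ref{sec:lower}}

\begin{proof}[{\bf Proof of Theorem~\ref{thm:lower}}]
Let $g$ be the largest integer with $g^{2g}\le k$, so that $g=\Theta(\log k/\log\log k)$. Let $\Gamma$ be a connected $g^2$-regular graph of girth at least $g$ with $n\le k$ vertices, and let $\dist$ be its graph distance. Give its edges capacity $1$ and length $1$. Attach to each vertex $a$ of $\Gamma$ a new terminal, by an edge of capacity $1$ and length $0$. We index this terminal by $a$ as well. Add $k-n$ isolated terminals, and call the resulting network $G$.

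Let $H$ be an $\alpha$-Schur complement, with total potential $\psi_{ab}$ between terminals $a$ and $b$. We show that $\alpha\ge(g-1)/2$. Suppose not.

{\it Capacities in $H$.} For a terminal $a$, setting all non-terminal voltages to $0$ gives
\[
\sum_b\psi_{ab}(z)=\cU_H(z\one_a)\le\cU_{G/K}(\alpha z\one_a)\le\alpha|z| .
\]
If $a$ is isolated the effective potential here is $0$, so the isolated terminals can be ignored. The limiting slopes $c_{ab}=\lim_{z\to\infty}\psi_{ab}(z)/z$ satisfy $\sum_bc_{ab}\le\alpha$ for every $a$.

{\it Lengths in $H$.} The vector $\dist(a,\cdot)$ has effective potential $0$, as we may give each vertex of $\Gamma$ the voltage of its terminal. Hence $\cU_H(\dist(a,\cdot)/\alpha)=0$, and so $\psi_{ab}(\dist(a,b)/\alpha)=0$. By convexity,
\begin{equation}\label{eq:hingebound}
\psi_{ab}(z)\le c_{ab}\big(|z|-\dist(a,b)/\alpha\big)_+ .
\end{equation}

{\it A lightly loaded edge.} For each pair with $\dist(a,b)\le2\alpha$, fix a shortest path in $\Gamma$ and put load $c_{ab}$ on it. The total load on the edges is at most $(n\alpha/2)\cdot2\alpha=n\alpha^2$. Since $\Gamma$ has $ng^2/2$ edges, some edge $e=uv$ has load at most $2\alpha^2/g^2$. Define
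\[
y_a=\big(2-\dist_{\Gamma-e}(u,a)/\alpha\big)_+ ,
\]
where $\dist_{\Gamma-e}$ is the distance after deleting $e$. Then $y_u=2$. Also $y_v=0$, because $\dist_{\Gamma-e}(u,v)\ge g-1>2\alpha$. The three-edge path through $e$ between the terminals $u$ and $v$ shows that $\cU_{G/K}(y)\ge|y_u-y_v|-1=1$.

On the other hand, all entries of $y$ lie in $[0,2]$. By~\eqref{eq:hingebound}, a pair with $\dist(a,b)>2\alpha$ contributes nothing to $\cU_H(y)$. Neither does a pair whose fixed path avoids $e$, since then $|y_a-y_b|\le\dist(a,b)/\alpha$. Every other pair contributes at most $2c_{ab}$. Hence $\cU_H(y)\le4\alpha^2/g^2<1$, which contradicts $\cU_{G/K}(y)\le\cU_H(y)$.
\end{proof}

\end{document}
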